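\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{expectation}{Expectation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sM}{\mathscr{M}}
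\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\hc}{\mathrm{H}_{\mathrm{c}}}
\newcommand{\hcusp}{\mathrm{H}_{\mathrm{cusp}}}
\newcommand{\htil}{\widetilde{\mathrm{H}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Automorphic cycles, completed cohomology and Ihara's lemma for $\GL(2)$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Emerton's completed cohomology is expected to contain every cohomological cuspidal representation of $\GL(n)$, in the lowest degree to which such representations contribute. We prove this for $\GL(2)$ over an arbitrary number field, for all primes $p$, all weights and all levels. More precisely, no non-zero cuspidal class in this degree becomes infinitely $p$-divisible in the tower of congruence covers. The proof uses automorphic cycles of auxiliary conductor, and needs neither Shimura varieties nor Galois representations attached to cusp forms. As a second application, we prove Ihara's lemma over any number field, at a fixed level, for all but finitely many $p$.
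\end{abstract}

\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section*{Introduction}

Let $G$ be a reductive group over a number field, with locally symmetric spaces $Y_K$, and let $p$ be a prime. The completed cohomology groups
\[
\htil^i(K^p)=\varprojlim_n\varinjlim_{K_p}\h^i(Y_{K^pK_p},\Z/p^n)
\]
of \cite{Eme06a} serve as spaces of $p$-adic automorphic forms for $G$. Classical forms enter through Emerton's \emph{edge map}
\[
\mathrm{edge}:\varinjlim_{K_p}\h^i(Y_{K^pK_p},\sV)\longrightarrow \htil^i(K^p)\otimes_{\Z_p}V,
\]
where $V$ is an algebraic representation of $G$ over a $p$-adic field and $\sV$ is its local system. This map can have a kernel, because a class can become more and more divisible by $p$ as the level grows. The fundamental class of a compact Shimura curve is an example.

Let $q$ be the lowest degree in which tempered cuspidal representations have cohomology. In the picture proposed in \cite{Eme06a,CE12,Eme14,CG18}, the following should hold.

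\begin{expectation}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item In degree $q$, the edge map is injective on tempered cuspidal cohomology. Thus each cohomological tempered cuspidal $\pi$ occurs in the locally algebraic vectors of $\htil^q$.
\item In degree $q$, non-Eisenstein classes modulo $p$ satisfy Ihara's lemma: the sum of the degeneracy maps at an unramified prime is injective.
\end{enumerate}
\end{expectation}

The usual approach to (1) is to control $\htil^i$ for all $i<q$. This can be done by hand when $q\leq2$. For larger $q$, existing methods use the geometry of Shimura varieties, together with hypotheses on the weight or on a residual Galois representation. For $\GL_2$ over a number field $F$ with $r_1$ real and $r_2$ complex places we have $q=r_1+r_2$, and for most $F$ neither method applies. We recall the known cases in \S\ref{sec:known}.

In \S\ref{sec:main} we prove (1) for $\GL_2$ over every number field. Let $\sV^\circ\subset\sV$ be the standard integral local system.

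\begin{thmintro}\label{thm:A}
Let $F$ be a number field, $p$ a prime, and $V$ an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}\GL_2$. Put $q=r_1+r_2$.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] Let $\phi\in\h^q(Y_K,\sV)$ be a non-zero cuspidal class. There is an integer $N$ such that, for every level $K'\subset K$, the pullback of $p^{-N}\phi$ lies outside the image of $\h^q(Y_{K'},\sV^\circ)$.
\item[(ii)] In degree $q$, the edge map is injective on cuspidal cohomology.
\end{enumerate}
\end{thmintro}

In particular every refinement of a cohomological cuspidal representation, of any slope, gives a point of Emerton's eigenvariety in degree $q$ (Corollary \ref{cor:eigen}). We do not prove that the edge map accounts for all locally algebraic vectors, and we prove no vanishing below degree $q$.

The idea is as follows. The class $\phi$ is detected by its integral over a cycle coming from the diagonal torus, and this integral is a critical $L$-value. If the cycle lifted to every $Y_{K'}$, then the $L$-value would bound the divisibility of $\phi$. It does not lift when $F$ has infinitely many units, since its fundamental group is a group of units. Given $K'$, we therefore pass to a cycle of auxiliary conductor $\fl_1\cdots\fl_m$, where $m$ depends only on $F$. We choose the $\fl_j$ so that every unit in the new fundamental group is a high $p$-power. Then a prime-to-$p$ multiple of the new cycle lifts to $Y_{K'}$.

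This multiplies the integral by an Euler factor at each $\fl_j$, and we need to bound the valuations of these factors independently of $K'$. Without Galois representations we cannot prescribe the Hecke eigenvalues at the $\fl_j$. Instead we work with two twists of the $L$-function at once, chosen so that their Euler factors cannot both be small.

In \S\ref{sec:ihara} we use the same cycles to prove the following case of (2), with trivial coefficients. The finite set of excluded primes $p$ does not depend on $K'$ or $v$.

\begin{thmintro}\label{thm:B}
Fix a number field $F$ and a level $K$. For all but finitely many $p$, the following hold.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] For every $K'\subset K$, the pullback $\hcusp^q(Y_K,\Fbar)\to\h^q(Y_{K'},\Fbar)$ is injective.
\item[(ii)] For every prime $v\nmid p$ at which $K$ is unramified, the sum of the two degeneracy maps
\[
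\hcusp^q(Y_K,\Fbar)^{\oplus2}\longrightarrow\h^q(Y_{K_0(v)},\Fbar)
\]
is injective.
\end{enumerate}
\end{thmintro}

The cycles and their relation to $L$-values are taken from work of Hida \cite{Hid94}, Dimitrov \cite{Dim13} and Barrera Salazar--Williams \cite{BW19}. Cutting down the units by auxiliary primes goes back to Chevalley \cite{Che51}. Modular symbols at auxiliary primes $\ell\equiv1\pmod{p^n}$ with unit Euler factor underlie the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN23}.

\section{Completed cohomology and evaluation maps}

\subsection{Set-up}

Let $F$ be a number field with ring of integers $\cO$ and adeles $\A=F_\infty\times\A_f$. Put $G=\GL_2$ and $q=r_1+r_2$. Fix an isomorphism $\C\cong\Qbar_p$, let $R=\overline{\Z}_p$, and normalise $v_p(p)=1$. We write $B^+$ and $B^-$ for the upper and lower triangular Borel subgroups, $N^\pm$ for their unipotent radicals, and
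\[
t(x)=\smat{x}{0}{0}{1},\qquad w=\smat{0}{1}{1}{0}.
\]
For each prime $\fl$, fix a uniformiser $\varpi_\fl$.

A \emph{level} is a neat open subgroup $K\subset G(\widehat\cO)$. It is \emph{unramified} at $\fl$ if it contains $G(\cO_\fl)$, and we use the same word for open subgroups of $\widehat\cO^\times$. Let $K_\infty^\circ\subset G(F_\infty)$ be the product of $\mathrm{SO}(2)^{r_1}\times\mathrm{U}(2)^{r_2}$ with the diagonally embedded scalars $\R_{>0}$, and let
\[
Y_K=G(F)\backslash G(\A)/KK_\infty^\circ .
\]
This is a manifold with the homotopy type of a finite complex. A left $G(\cO\otimes\Z_p)$-module $M$ defines a local system $\sM$ on $Y_K$, through the action $(g,m)\cdot k=(gk,k_p^{-1}m)$ of $K$.

An irreducible algebraic representation has the form
\[
V=\bigotimes_{\sigma:F\to\Qbar_p}\mathrm{Sym}^{k_\sigma}(\Qbar_p^2)\otimes{\det}^{m_\sigma}.
\]
Replacing $\Qbar_p$ by $R$ gives a lattice $V^\circ$. We put $\h^q(V)=\varinjlim_K\h^q(Y_K,\sV)$ and define $\hc^q(V)$ similarly. These carry actions of $G(\A_f)\times\{\pm1\}^{r_1}$, where the signs act by translation by $t(\pm1)$ at the real places.

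\subsection{Cuspidal cohomology}\label{sec:cusp}

We recall some standard facts; see \cite[\S3]{Har87} and \cite{Hid94}. The cuspidal subspace of $\h^q(V)$ is
\begin{equation}\label{eq:cusp}
\hcusp^q(V)=\bigoplus_\pi\bigoplus_\epsilon\pi_f\otimes\epsilon .
\end{equation}
Here $\pi$ runs over the cuspidal automorphic representations for which $\pi_\infty\otimes V$ has relative Lie algebra cohomology, and $\epsilon$ runs over all characters of $\{\pm1\}^{r_1}$. By strong multiplicity one, the summands are irreducible and pairwise non-isomorphic. If such a $\pi$ exists, then $k_\sigma=k_{\bar\sigma}$ for all $\sigma$. Moreover its central character $\omega$ is algebraic, with infinity type equal up to sign to $(k_\sigma+2m_\sigma)_\sigma$.

Cuspidal classes are represented by rapidly decreasing forms, so they lift equivariantly to $\hc^q(V)$ \cite{Bor81}. We use this lift without changing notation.

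\subsection{Divisible classes and the edge map}

\begin{definition}
Let $\h^q(V)^\circ$ be the image of $\varinjlim_K\h^q(Y_K,\sV^\circ)$ in $\h^q(V)$. The space of \emph{divisible classes} is
\[
D(V)=\bigcap_{N\geq0}p^N\h^q(V)^\circ .
\]
\end{definition}

Theorem \ref{thm:A}(i) says that $D(V)\cap\hcusp^q(V)=0$.

To define the edge map, choose models $V_L^\circ\subset V_L$ over a finite extension $L/\Q_p$. The local system $\sV_L^\circ/p^n$ is constant once $K_p$ is small enough. Reduction modulo $p^n$ and pullback therefore give a map
\[
\h^q(Y_{K^pK_p},\sV_L^\circ)\longrightarrow\htil^q(K^p)\otimes_{\Z_p}V_L^\circ .
\]
Inverting $p$ and letting $K_p$ shrink gives the edge map. It is equivariant for $G(F\otimes\Q_p)$, for the signs, and for the Hecke operators away from $p$ \cite[\S2.2]{Eme06a}.

\begin{lemma}\label{lem:D}
The set $D(V)$ is a $\Qbar_p$-subspace stable under $G(\A_f)\times\{\pm1\}^{r_1}$. It contains the kernel of the edge map.
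\end{lemma}

\begin{proof}
It is an $R$-module stable under $p^{-1}$. If $g_pV^\circ\subset p^{-a}V^\circ$, then $g\h^q(V)^\circ\subset p^{-a}\h^q(V)^\circ$, and so $g$ preserves $D(V)$.

Let $\phi$ be an integral class in the kernel of the edge map. Then some multiple $p^a\phi$ maps to zero in $\htil^q(K^p)\otimes V_L^\circ$. For each $n$, the class $p^a\phi$ therefore vanishes in $\h^q(Y_{K'},\sV_L^\circ/p^n)$ for some $K'$. Hence it is divisible by $p^n$ in $\h^q(Y_{K'},\sV_L^\circ)$.
\end{proof}

So part (ii) of Theorem \ref{thm:A} follows from part (i). For the latter we may normalise $V$.

\begin{lemma}\label{lem:twist}
It suffices to prove Theorem \ref{thm:A}(i) when $m_\sigma\leq0\leq m_\sigma+k_\sigma$ for all $\sigma$.
\end{lemma}

\begin{proof}
Assume $\hcusp^q(V)\neq0$, and put $n_\sigma=k_\sigma+2m_\sigma$. By \cite{Wei56}, a tuple of integers is the infinity type of an algebraic Hecke character exactly in the following cases: it is constant; or it factors through the embeddings of a CM subfield of $F$, and the sum of its entries at $\sigma$ and $\bar\sigma$ is constant.

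If $n$ is constant, put $i_\sigma=\lfloor n_\sigma/2\rfloor$. Otherwise choose a CM type of such a subfield, and let $i_\sigma$ be $n_\sigma/2$, rounded up if $\sigma$ lies over the CM type and rounded down if not. Since $k_\sigma=k_{\bar\sigma}$, the integers $n_\sigma$ and $n_{\bar\sigma}$ have the same parity, so $i_\sigma+i_{\bar\sigma}$ is constant. In both cases $i$ is an infinity type. As $n_\sigma\equiv k_\sigma\pmod 2$, we also have $|2i_\sigma-n_\sigma|\leq k_\sigma$, that is, $m_\sigma\leq i_\sigma\leq m_\sigma+k_\sigma$.

Let $\eta:F^\times\backslash\A^\times\to R^\times$ be the $p$-adic avatar of an algebraic Hecke character, with $\eta(u)=\prod_\sigma\sigma(u_p)^{i_\sigma}$ for $u\in\widehat\cO^\times$ near $1$. For small $K$, the function $\eta\circ\det$ trivialises the integral local system of $\nu=\prod_\sigma(\sigma\circ\det)^{-i_\sigma}$. Multiplication by it is an isomorphism $\h^q(V)\to\h^q(V\otimes\nu)$ preserving integral classes and cuspidal classes. The representation $V\otimes\nu$ has the required form.
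\end{proof}

We make this assumption from now on. There is then a non-zero linear form $\lambda:V\to\Qbar_p$, unique up to scaling, that is invariant under the algebraic torus $t(\mathrm{Res}_{F/\Q}\GL_1)$. We scale it so that $\lambda(V^\circ)=R$.

\subsection{Evaluation maps}\label{sec:ev}

We first describe the cusps. Put $Y_K^\pm=B^\pm(F)\backslash G(\A)/KK_\infty^\circ$. These are covering spaces of $Y_K$, and left multiplication by $w$ identifies them over $Y_K$. Using the Iwasawa decomposition, define a height on $Y_K^+$ by
\[
\mathrm{ht}\big(\smat{a}{b}{0}{d}k\big)=|a/d|_{\A}.
\]
By reduction theory, for large $T$ the set $\{\mathrm{ht}>T\}\subset Y_K^+$ maps homeomorphically onto an open subset of $Y_K$. The complements of these open sets are compact and exhaust $Y_K$. The inclusion $\{\mathrm{ht}>T\}\subset Y_K^+$ is a homotopy equivalence.

We use the cycles of \cite[\S5]{BW19}, with general coefficients as in \cite[\S I.3]{BW21}. Let $g\in G(\A_f^p)$, and let $U\subset\widehat\cO^\times$ be an open subgroup with $t(U)\subset gKg^{-1}$. Write $\mathbb{S}\subset F_\infty^\times$ for the product of the unit circles at the complex places, and put
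\[
X_U=F^\times\backslash\A^\times/U\mathbb{S}.
\]
Its component group is the narrow ray class group $\Cl(U)$. Each component is isomorphic to $\R_{>0}^q/E(U)$, where $E(U)$ is the group of totally positive units in $U$. As $K$ is neat, $E(U)$ is free of rank $q-1$. We fix an orientation of $\R_{>0}^q$, which gives each $X_U$ a translation-invariant orientation.

The formula $x\mapsto t(x)g$ defines a map $\iota_g:X_U\to Y_K$, and also lifts $\iota_g^\pm:X_U\to Y_K^\pm$. We have
\begin{equation}\label{eq:height}
\mathrm{ht}(t(x)g)=|x|\,\mathrm{ht}(g),\qquad \mathrm{ht}(wt(x)g)=|x|^{-1}\mathrm{ht}(wg).
\end{equation}
Since the norm one subgroup of $X_U$ is compact, $\iota_g$ is proper. The form $\lambda$ induces a map from $\iota_g^*\sV^\circ$ to the constant sheaf $R$.

\begin{definition}
Let $M$ be $V$, $V^\circ$ or $V^\circ/\fa V^\circ$, where $\fa\subset R$ is an ideal. For $\Phi\in\hc^q(Y_K,\sM)$ and $f:\Cl(U)\to R$, define
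\[
\Ev_U(\Phi,g,f)=\int_{X_U}f\cdot\lambda(\iota_g^*\Phi).
\]
This lies in $\Qbar_p$, $R$ or $R/\fa$ respectively, and is compatible with change of coefficients.
\end{definition}

Suppose $K'\subset K$ and $U'\subset U$, with $t(U')\subset gK'g^{-1}$. The covering $X_{U'}\to X_U$ has total degree $[U:U']$, and degree $[E(U):E(U')]$ on each component. Hence for $f':\Cl(U')\to R$ we have
\begin{equation}\label{eq:level}
\Ev_{U'}(\Phi|_{K'},g,f')=[E(U):E(U')]\cdot\Ev_U(\Phi,g,f),\qquad\text{where } f(c)=\sum_{c'\mapsto c}f'(c').
\end{equation}

Let $\chi$ be a finite order Hecke character and $\phi\in\hc^q(V)$. By \eqref{eq:level}, the number
\[
I(\phi,\chi)=[\widehat\cO^\times:U]^{-1}\,\Ev_U(\phi,1,\chi)
\]
is independent of the sufficiently small subgroup $U$. For $g\in G(\A_f^p)$ and $y\in(\A_f^p)^\times$ we have
\begin{equation}\label{eq:equivariance}
\Ev_U(\phi,g,\chi)=[\widehat\cO^\times:U]\,I(g\phi,\chi),\qquad I(t(y)\phi,\chi)=\chi(y)^{-1}I(\phi,\chi),
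\end{equation}
the first whenever its left-hand side is defined.

\subsection{Known cases}\label{sec:known}

We list the closest earlier results. Where they apply, they typically give more than injectivity of the edge map.

\begin{itemize}\setlength{\itemsep}{0pt}
\item[--] \textbf{Small degree.} For $F=\Q$, Emerton showed that the edge map identifies classical cohomology with the locally algebraic vectors \cite{Eme06a}. Hill \cite{Hil07} treated degrees $1$ and $2$ for simply connected groups. For $\mathrm{SL}_2$ this reaches the fields with $r_1+r_2\leq2$.

\item[--] \textbf{Totally real fields.} Caraiani--Tamiozzo \cite{CT23} prove concentration in the middle degree after localising at a residual representation with non-solvable image. Lan--Pan \cite{LP26} show that sufficiently regular infinitesimal characters do not occur below the middle degree, and Pan \cite{Pan26} gives further restrictions on these degrees.

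\item[--] \textbf{Fields with a complex place.} For CM fields, completed cohomology can be studied through the boundary of unitary Shimura varieties, under residual hypotheses; see \cite{ACC23,Iva26}. For general $F$, the vanishing conjecture of \cite{CG18} would give injectivity at non-Eisenstein maximal ideals. We know of no earlier unconditional result when $q\geq3$ and $F$ is neither totally real nor CM.

\item[--] \textbf{Ihara's lemma.} This is known for $\Q$ \cite{Rib84}, for imaginary quadratic fields \cite{Klo08,CV19}, and for totally real fields under large image hypotheses \cite{Dim09}. For general $F$, a version for $\mathrm{PGL}_2$ is \cite[Conjecture D]{IKM22}.
\end{itemize}

\section{Cuspidal classes at infinite level}\label{sec:main}

In this section we fix a summand $\pi_f\otimes\epsilon$ of \eqref{eq:cusp}, with central character $\omega$. If $\pi$ is unramified at $\fl$, we write $a_\fl$ for the eigenvalue of the double coset of $t(\varpi_\fl)$. We view finite order Hecke characters, and the $p$-adic avatar of $\omega$, as characters of $\Gal_F$. We normalise this so that the value at an arithmetic Frobenius at $\fl\nmid p$ is the value at $\varpi_\fl$.

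\subsection{Two non-vanishing twists}

Let $\Lambda(s,\pi\otimes\chi)$ be the completed $L$-function, normalised as in \cite{JL70}. Note that $\pi$ need not be unitary. We say that $\chi$ has \emph{sign} $\epsilon$ if its restriction to $\{\pm1\}^{r_1}\subset F_\infty^\times$ is $\epsilon$. The following is the usual integral formula; see \cite{Hid94} or \cite[Thm.~5.5]{BW19}.

\begin{proposition}\label{prop:hecke}
Let $\chi$ be a finite order Hecke character of sign $\epsilon$. If $\Lambda(\tfrac12,\pi\otimes\chi)\neq0$, then $I(-,\chi)$ is non-zero on $\pi_f\otimes\epsilon$.
\end{proposition}

We recall how this arises. Restricting a cuspidal differential form to $X_U$ shows that $I(\phi,\chi)$ is a non-zero multiple of the Hecke integral $\int\varphi(t(x))\chi(x)\,d^\times x$ of a cusp form $\varphi\in\pi$. The finite component of $\varphi$ is $\phi$, and its archimedean component depends only on $\epsilon$ and $\lambda$. The integral is a product of local zeta integrals. At the finite places we can choose $\phi$ so that these are the local $L$-factors \cite{JL70}. At the infinite places they are Mellin transforms of an exponential or of a $K$-Bessel function, and the calculation in \cite{Hid94} gives a non-zero multiple of the $\Gamma$-factor.

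\begin{theorem}[Rohrlich \cite{Roh89}]\label{thm:rohrlich}
Let $\Pi$ be a cuspidal automorphic representation of $G(\A)$, let $s_0\in\C$, and let $S$ be a finite set of primes. There are infinitely many finite order Hecke characters $\psi$, trivial at infinity and unramified at $S$, such that $\Lambda(s_0,\Pi\otimes\psi)\neq0$.
\end{theorem}

\begin{corollary}\label{cor:twists}
There are finite order Hecke characters $\chi_1,\chi_2$ and a prime $\fw\nmid p$ such that:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] both $I(-,\chi_1)$ and $I(-,\chi_2)$ are non-zero on $\pi_f\otimes\epsilon$;
\item[(b)] $\pi$ and $\chi_1$ are unramified at $\fw$, while $\chi_2$ is ramified at $\fw$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:rohrlich} to a twist of $\pi$ by a finite order character of sign $\epsilon$. This gives $\chi_1$ of sign $\epsilon$ with $\Lambda(\frac12,\pi\otimes\chi_1)\neq0$. Apply it again to $\pi\otimes\chi_1$, with $S$ containing the primes above $p$ and those where $\pi$ or $\chi_1$ ramifies. Only finitely many finite order characters are unramified at all primes, so we can take $\psi$ to be ramified at some $\fw\notin S$. Put $\chi_2=\chi_1\psi$ and use Proposition \ref{prop:hecke}.
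\end{proof}

We fix such data, together with an element $\gamma_0$ of an inertia group at $\fw$ for which
\[
\zeta=\chi_2(\gamma_0)\neq1 .
\]
Then $\chi_1(\gamma_0)=\omega(\gamma_0)=1$. Since $\fw\nmid p$, the element $\gamma_0$ fixes all $p$-power roots of unity and all $p$-power roots of units of $F$.

\subsection{Cycles of auxiliary conductor}

Let $K$ be a level and let $t(U)\subset K$. Let $\bl=(\fl_1,\dots,\fl_m)$ be a tuple of $m\geq2$ distinct primes, not dividing $p$, at which $K$ and $U$ are unramified. Define elements of $G(F_\fl)$ by
\[
n_\fl^+=\smat{1}{\varpi_\fl^{-1}}{0}{1},\qquad n_\fl^-=\smat{1}{0}{\varpi_\fl^{-1}}{1}.
\]
Put $g_1=n^-_{\fl_1}$ and $g_j=n^+_{\fl_j}$ for $j\geq2$. For $J\subset\{1,\dots,m\}$, put $g_J=\prod_{j\in J}g_j$. Finally let
\[
U_\bl=\{u\in U:u\equiv1\ (\mathrm{mod}\ \fl_j)\text{ for all }j\}.
\]
Then $t(U_\bl)\subset g_JKg_J^{-1}$ for every $J$.

\begin{definition}
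For $\Phi\in\hc^q(Y_K,\sM)$ and $f:\Cl(U_\bl)\to R$, define
\[
\Theta_{U,\bl}(\Phi,f)=\sum_J(-1)^{m-|J|}\,\Ev_{U_\bl}(\Phi,g_J,f).
\]
\end{definition}

We use both upper and lower triangular matrices so that the two ends of the cycle each cancel (Proposition \ref{prop:boundary}). We first compute the effect on the integral.

\begin{proposition}\label{prop:euler}
Let $\phi\in(\pi_f\otimes\epsilon)^K$, and let $\chi$ be a character of $\Cl(U)$. Then
\[
\Theta_{U,\bl}(\phi,\chi)=e^-_{\fl_1}(\chi)\prod_{j=2}^m e^+_{\fl_j}(\chi)\cdot\Ev_U(\phi,1,\chi),
\]
where, with $x=\chi(\varpi_\fl)$ and $\omega_\fl=\omega(\varpi_\fl)$,
\[
e_\fl^+(\chi)=-(\Nm\fl-a_\fl x+\omega_\fl x^2),\qquad
e_\fl^-(\chi)=-\frac{1-a_\fl x+\Nm\fl\cdot\omega_\fl x^2}{\omega_\fl x^2}.
\]
\end{proposition}

\begin{proof}
Write $I=I(-,\chi)$. By \eqref{eq:equivariance},
\[
\Theta_{U,\bl}(\phi,\chi)=[\widehat\cO^\times:U]\prod_j(\Nm\fl_j-1)\cdot I\Big(\prod_j(g_j-1)\phi\Big).
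\]
So it is enough to show that, for $\fl=\fl_j$ and any $\phi'\in\pi_f\otimes\epsilon$ fixed by $G(\cO_\fl)$,
\begin{equation}\label{eq:local}
(\Nm\fl-1)\,I\big((n_\fl^\pm-1)\phi'\big)=e_\fl^\pm(\chi)\,I(\phi').
\end{equation}
Put $\varpi=\varpi_\fl$, and let $b$ run over representatives of $\cO/\fl$ that include $0$. The Hecke operator at $\fl$ has coset representatives $t(\varpi)\smat{1}{b/\varpi}{0}{1}$ and $\smat{1}{0}{0}{\varpi}$. For $b\neq0$, the matrix $\smat{1}{b/\varpi}{0}{1}$ is conjugate to $n_\fl^+$ under $t(\cO_\fl^\times)$, which fixes both $\phi'$ and $I$. Hence
\[
a_\fl I(\phi')=x^{-1}\big[I(\phi')+(\Nm\fl-1)I(n_\fl^+\phi')\big]+\omega_\fl x\,I(\phi').
\]
Using instead the representatives $\smat{1}{0}{0}{\varpi}\smat{1}{0}{b/\varpi}{1}$ and $t(\varpi)$ gives
\[
a_\fl I(\phi')=\omega_\fl x\big[I(\phi')+(\Nm\fl-1)I(n_\fl^-\phi')\big]+x^{-1}I(\phi').
\]
These two identities rearrange to \eqref{eq:local}.
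\end{proof}

\subsection{Vanishing on boundary classes}

The cycles $X_U$ are not compact, so the evaluation maps are defined on compactly supported cohomology. Theorem \ref{thm:A} concerns divisibility in ordinary cohomology, and the next result lets us pass between the two.

\begin{proposition}\label{prop:boundary}
Let $\fa\subset R$ be a non-zero ideal and let $M=V^\circ/\fa V^\circ$. If $\Phi\in\hc^q(Y_K,\sM)$ maps to zero in $\h^q(Y_K,\sM)$, then $\Theta_{U,\bl}(\Phi,f)=0$ for all $f$.
\end{proposition}

We need a form of the familiar fact that unipotent elements away from $p$ act trivially on the $p$-primary cohomology of a boundary stratum (compare \cite{NT16}). Write $X=X_{U_\bl}$.

\begin{lemma}\label{lem:unipotent}
Fix a sign $\pm$, let $\fl=\fl_j$, and let $g=g_J$ with $j\notin J$. Put $n=n_\fl^\pm$. For every $\xi\in\h^i(Y_K^\pm,\sM)$, we have
\[
\lambda\big((\iota^\pm_{ng})^*\xi\big)=\lambda\big((\iota_g^\pm)^*\xi\big)\quad\text{in }\h^i(X,R/\fa).
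\]
\end{lemma}

\begin{proof}
Let $P=N^\pm\rtimes t(\GL_1)$. Put $C=N^\pm(\A_f)\cap gKg^{-1}$ and $C'=C\cdot N^\pm(\fl^{-1}\cO_\fl)$. Both are normalised by $t(U_\bl)$, and $[C':C]=\Nm\fl$. Define
\[
Z=P(F)\backslash P(\A)/C\,t(U_\bl\mathbb{S}),\qquad Z'=P(F)\backslash P(\A)/C'\,t(U_\bl\mathbb{S}).
\]
These are bundles of compact tori over $X$. The projection $\rho:Z\to Z'$ is, on each fibre, an isogeny of degree $\Nm\fl$. Since $C$ and $C'$ agree at $p$, the module $M$ defines compatible local systems on $Z$ and $Z'$.

We claim that $\rho^*$ is an isomorphism on cohomology with coefficients in $\sM$. On a fibre, it is restriction $\h^*(\Gamma',M)\to\h^*(\Gamma,M)$ for lattices $\Gamma\subset\Gamma'$ of index prime to $p$. The module $M$ is killed by a power of $p$, and $\Gamma'$ acts on it through a finite $p$-group. So $M$ has a finite filtration with trivial action on the graded pieces. For such a piece $A$ we have $\h^*(\Gamma,A)=\Hom(\bigwedge^*\Gamma,A)$, and restriction is an isomorphism. The claim follows from the five lemma and the Leray spectral sequence.

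Let $\mu:Z\to Y_K^\pm$ be the map $y\mapsto yg$. There are two sections $s_0,s_1:X\to Z$, given by $s_0(x)=t(x)$ and $s_1(x)=t(x)n$. The second is well defined because the commutator of $n$ and $t(u)$ lies in $N^\pm(\cO_\fl)$ for $u\in U_\bl$. We have $\iota_g^\pm=\mu s_0$ and $\iota_{ng}^\pm=\mu s_1$, while $\rho s_0=\rho s_1$ because $n\in C'$. By the claim, $\mu^*\xi$ is pulled back from $Z'$, so its pullbacks under $s_0$ and $s_1$ agree. This identification is compatible with $\lambda$, as $n$ is trivial at $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
By the description of the cusps in \S\ref{sec:ev}, there is an exact sequence
\[
\h^{q-1}(Y_K^+,\sM)\xrightarrow{\ \delta\ }\hc^q(Y_K,\sM)\longrightarrow\h^q(Y_K,\sM).
\]
Write $\Phi=\delta\xi^+$, and let $\xi^-$ be the class on $Y_K^-$ corresponding to $\xi^+$.

The manifold $X$ has two ends, $|x|\gg1$ and $|x|\ll1$. By \eqref{eq:height}, the first is mapped into $\{\mathrm{ht}>T\}$ by $\iota_g^+$, and the second by $w\iota_g^-$. By naturality of the connecting map, $\lambda(\iota_g^*\Phi)$ is the image, under the connecting map for $X$, of the restrictions of $\lambda((\iota_g^+)^*\xi^+)$ and $\lambda((\iota_g^-)^*\xi^-)$ to the respective ends. It therefore suffices to show that, for each sign,
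\[
\sum_J(-1)^{|J|}\lambda\big((\iota_{g_J}^\pm)^*\xi^\pm\big)=0 .
\]
By Lemma \ref{lem:unipotent}, the terms cancel in pairs. For the sign $-$ we pair $J$ with $J\sqcup\{1\}$, and for the sign $+$ we pair $J$ with $J\sqcup\{2\}$.
\end{proof}

\subsection{The choice of auxiliary primes}

Fix $U$ on which $\chi_1$ and $\chi_2$ are trivial, with $E=E(U)$ free of rank $r=q-1$. Consider the Kummer homomorphism
\[
\kappa:\Gal_{F(\mu_{p^\infty})}\longrightarrow\Hom(E,\Z_p(1)),\qquad \kappa(\tau)(u)=\big(\tau(u^{1/p^n})/u^{1/p^n}\big)_n .
\]

\begin{lemma}\label{lem:kummer}
The image under $\kappa$ of the commutator subgroup of $\Gal_F$ is open.
\end{lemma}

\begin{proof}
First suppose that $\kappa$ does not have open image. Then some non-zero $u\in E\otimes\Z_p$ is killed by every $\kappa(\tau)$. The class of $u$ in $\h^1(F,\Z_p(1))$ is then inflated from the finite group $\h^1(\Gal(F(\mu_{p^\infty})/F),\Z_p(1))$. This is impossible, because the torsion-free group $E\otimes\Z_p$ injects into $\h^1(F,\Z_p(1))$.

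So $\kappa$ has open image. Now choose $\gamma\in\Gal_F$ on which the $p$-adic cyclotomic character takes a value $z\neq1$, and note that $\kappa(\gamma\tau\gamma^{-1}\tau^{-1})=(z-1)\kappa(\tau)$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $\fl\nmid p$ be a prime at which $\pi,\chi_1,\chi_2$ are unramified, with $\chi_1(\varpi_\fl)=1$ and $\chi_2(\varpi_\fl)=\zeta$. Suppose that $\Nm\fl-1$ and $\omega_\fl-1$ both have valuation greater than $2v_p(1-\zeta)$. Then for at least one $i\in\{1,2\}$, both $e_\fl^+(\chi_i)$ and $e_\fl^-(\chi_i)$ have valuation at most $2v_p(1-\zeta)$.
\end{lemma}

\begin{proof}
Put $Q(x)=1-a_\fl x+x^2$. Whatever the value of $a_\fl$, we have
\[
Q(\zeta)-\zeta Q(1)=(1-\zeta)^2 .
\]
So $Q(1)$ or $Q(\zeta)$ has valuation at most $2v_p(1-\zeta)$. Up to a unit, each $e_\fl^\pm(\chi_i)$ differs from $Q(\chi_i(\varpi_\fl))$ by an element of valuation greater than $2v_p(1-\zeta)$.
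\end{proof}

\begin{proposition}\label{prop:primes}
Let $U'\subset U$ be an open subgroup, let $S$ be a finite set of primes, and put $m=q+1$. There are $i\in\{1,2\}$ and a tuple $\bl$ of $m$ distinct primes outside $S$, not dividing $p$, at which $\pi$ and $U'$ are unramified, such that:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] $v_p(e^\pm_{\fl_j}(\chi_i))\leq2v_p(1-\zeta)$ for every $j$ and both signs;
\item[(b)] the index $[E(U_\bl):E(U'_\bl)]$ is prime to $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:kummer}, there are $\tau_1,\dots,\tau_{2m-1}$ in the commutator subgroup of $\Gal_F$ such that any $r$ of the $\kappa(\tau_j)$ are linearly independent. There is then an integer $b\geq0$ with the following property, for all $n\geq b$: if $u\in E$ satisfies $\kappa(\tau_j)(u)\equiv0\pmod{p^n}$ for at least $r$ values of $j$, then $u\in E^{p^{n-b}}$. Fix
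\[
n>\max\big\{2v_p(1-\zeta),\ b+v_p([U:U'])\big\}.
\]

Let $F'/F$ be a finite Galois extension containing $\mu_{p^n}$ and the $p^n$-th roots of $E$, such that $\chi_1$, $\chi_2$ and $\omega\bmod p^n$ factor through $\Gal(F'/F)$. By Chebotarev's theorem, we can choose distinct primes $\fl_1,\dots,\fl_{2m-1}$, avoiding any given finite set, such that $\gamma_0\tau_j$ is a Frobenius element at $\fl_j$ in $\Gal(F'/F)$. Every character of $\Gal_F$ is trivial on $\tau_j$. Therefore
\[
\chi_1(\varpi_{\fl_j})=1,\qquad\chi_2(\varpi_{\fl_j})=\zeta,\qquad\Nm\fl_j\equiv\omega_{\fl_j}\equiv1\pmod{p^n}.
\]
By Lemma \ref{lem:dichotomy}, each of these $2m-1$ primes satisfies the bound in (a) for at least one value of $i$. So $m$ of them satisfy it for the same $i$. Let $\bl$ consist of these.

Let $u\in E(U_\bl)$, and let $\fl_j$ be one of the primes in $\bl$. Since $u\equiv1\pmod{\fl_j}$, Hensel's lemma shows that $X^{p^n}-u$ splits over $F_{\fl_j}$. Thus $\gamma_0\tau_j$ fixes its roots. So does $\gamma_0$, and hence $\kappa(\tau_j)(u)\equiv0\pmod{p^n}$. As $m\geq r$, we deduce that $u\in E^{p^{n-b}}$. By the choice of $n$, the image of $u$ in $U/U'$ has order prime to $p$. Since $E(U_\bl)/E(U'_\bl)$ embeds in $U/U'$, this proves (b).
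\end{proof}

\subsection{A uniform bound on divisibility}

A vector space is not the union of two proper subspaces. So by Corollary \ref{cor:twists} there is $\phi\in\pi_f\otimes\epsilon$ with $I(\phi,\chi_1)\neq0$ and $I(\phi,\chi_2)\neq0$. After scaling, $\phi$ is the image of a class $\Phi\in\hc^q(Y_K,\sV^\circ)$ for some level $K$. Choose $U$ with $t(U)\subset K$, on which $\chi_1$ and $\chi_2$ are trivial, and put
\begin{equation}\label{eq:c}
c=\max_{i=1,2}v_p\big(\Ev_U(\Phi,1,\chi_i)\big)+2(q+1)\,v_p(1-\zeta)<\infty .
\end{equation}

\begin{proposition}\label{prop:key}
Let $K'\subset K$ be any level, let $y\in R$, and let $\fa\subset R$ be a non-zero ideal. If $y\Phi$ maps to zero in $\h^q(Y_{K'},\sV^\circ/\fa\sV^\circ)$, then $\fa$ contains an element of valuation at most $v_p(y)+c$.
\end{proposition}

\begin{proof}
Choose $U'\subset U$ with $t(U')\subset K'$. Let $i$ and $\bl$ be given by Proposition \ref{prop:primes}, with $S$ the set of primes at which $K'$ ramifies. Choose $f':\Cl(U'_\bl)\to R$ whose sum over each fibre of the surjection $\Cl(U'_\bl)\to\Cl(U_\bl)$ is the corresponding value of $\chi_i$. By \eqref{eq:level},
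\[
\Theta_{U',\bl}(\Phi|_{K'},f')=[E(U_\bl):E(U'_\bl)]\cdot\Theta_{U,\bl}(\Phi,\chi_i).
\]
By Propositions \ref{prop:euler} and \ref{prop:primes}, this element of $R$ has valuation at most $c$. By Proposition \ref{prop:boundary}, applied at level $K'$ to the reduction of $y\Phi$, its product with $y$ lies in $\fa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $D(V)\cap\hcusp^q(V)\neq0$. By Lemma \ref{lem:D}, this is a subrepresentation of \eqref{eq:cusp}, so it contains a summand $\pi_f\otimes\epsilon$. Choose $\phi$, $\Phi$ and $c$ as above for this summand, and take an integer $N>c$.

Since $\phi\in p^N\h^q(V)^\circ$, there are a level $K'\subset K$ and a class $\Psi\in\h^q(Y_{K'},\sV^\circ)$ such that the image of $\Phi$ differs from $p^N\Psi$ by a torsion class. Suppose $p^a$ kills this difference. Then $p^a\Phi$ maps to zero in $\h^q(Y_{K'},\sV^\circ/p^{a+N})$. Proposition \ref{prop:key} gives $a+N\leq a+c$, a contradiction. This proves (i), and (ii) follows from Lemma \ref{lem:D}.
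\end{proof}

\begin{corollary}\label{cor:eigen}
Let $\pi$ be a cuspidal automorphic representation of $G(\A)$, cohomological for an arbitrary irreducible $V$, and let $K^p$ be a tame level with $\pi_f^{K^p}\neq0$. Let $L/\Q_p$ be a sufficiently large finite extension. For each sign $\epsilon$ there is an embedding
\[
\pi_f^{K^p}\otimes V_L^\vee\hookrightarrow\big(\htil^q(K^p)\otimes_{\Z_p}L\big)^\epsilon,
\]
equivariant for $G(F\otimes\Q_p)$ and for the Hecke operators away from $p$. In particular, every refinement of $\pi$ defines a point of Emerton's eigenvariety of tame level $K^p$ and degree $q$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:A}(ii), the edge map gives a non-zero equivariant map between these spaces. Its source is irreducible under the combined actions, so it is injective.

The eigenvariety is defined from the support of the locally analytic Jacquet module of $\htil^q(K^p)$ \cite[\S2.3]{Eme06a}. A refinement is a character occurring in the smooth Jacquet module of $\pi_p$. The last assertion follows because Emerton's Jacquet functor is left exact, and sends $\pi_p\otimes V_L^\vee$ to the tensor product of the smooth Jacquet module with the highest weight line \cite[Prop.~4.3.6]{Eme06b}.
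\end{proof}

\begin{remark}
One often divides $Y_K$ further by the whole connected centre of $G(F_\infty)$, as for Hilbert modular varieties. Pullback to $Y_K$ is an isomorphism on cuspidal cohomology in degree $q$, and it sends integral classes to integral classes. So Theorem \ref{thm:A} also holds with that convention.
\end{remark}

\section{Ihara's lemma}\label{sec:ihara}

\subsection{Statement}

We now take trivial coefficients, fix a level $K$, and let $p$ vary. Cuspidal cohomology is defined over $\Q$. Each summand of \eqref{eq:cusp} is defined over a number field, in both ordinary and compactly supported cohomology \cite{Har87,Hid94}.

Let $H\subset\h^q(Y_K,\Z)$ be the saturated subgroup of classes that become cuspidal over $\C$, and define
\[
\hcusp^q(Y_K,\Fbar)=H\otimes\Fbar\subset\h^q(Y_K,\Fbar).
\]
If $\h^*(Y_K,\Z)$ has no $p$-torsion, this contains the localisation of $\h^q(Y_K,\Fbar)$ at every non-Eisenstein maximal ideal.

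For a prime $v$ at which $K$ is unramified, put $t_v=t(\varpi_v)$ and $K_0(v)=K\cap t_vKt_v^{-1}$. The map in Theorem \ref{thm:B}(ii) is $(\phi,\phi')\mapsto\phi+t_v\phi'$. Since the excluded primes $p$ depend on $K$, the theorem does not cover the Taylor--Wiles levels used in \cite{IKM22}.

\subsection{Reduction to a single eigenclass}\label{sec:reduction}

In characteristic zero, the map of Theorem \ref{thm:B}(ii) is injective, since the local components of cuspidal representations are infinite-dimensional. For any one $v$, it is therefore injective modulo all but finitely many $p$. So we may discard finitely many $v$, as well as finitely many $p$.

Write $H\otimes\Qbar=\bigoplus_sW_s$, where $s$ runs over the finitely many pairs $(\pi,\epsilon)$ of level $K$. The $W_s$ are simple and pairwise non-isomorphic under the Hecke operators and signs. By the density theorem, there is a finite set $\Sigma$ of primes such that the signs and the Hecke operators supported at $\Sigma$ generate $\prod_s\mathrm{End}(W_s)$. This remains true modulo all but finitely many $p$. Fix a non-zero $\phi_s\in W_s$ for each $s$, and write a bar for reduction modulo the maximal ideal of $R$.

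The classes that die at some level $K'$ form a submodule for these operators. For $v\notin\Sigma$, so does the kernel of the map in Theorem \ref{thm:B}(ii). It therefore suffices to prove the following for each $s$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i$'$)] $\bar\phi_s$ is non-zero at every level $K'\subset K$;
\item[(ii$'$)] $\bar\phi_s$ and $t_v\bar\phi_s$ are linearly independent at level $K_0(v)$.
\end{enumerate}

Fix $s=(\pi,\epsilon)$. The choices of $\chi_1,\chi_2,\fw$ and $\gamma_0$ in \S\ref{sec:main} involve $p$ only through the condition $\fw\nmid p$, so we can make them once for almost all $p$. The translates of $\phi_s$ span $\pi_f\otimes\epsilon$. Hence there is $\beta\in\Z[G(\A_f)]$ such that $\phi=\beta\phi_s$ has $I(\phi,\chi_1)\neq0$ and $I(\phi,\chi_2)\neq0$. For almost all $v$, a failure of (i$'$) or (ii$'$) for $\phi_s$ gives the same failure for $\phi$ at a smaller level. So we may replace $\phi_s$ by $\phi$ and shrink $K$.

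Choose $U$ as in \eqref{eq:c}. The numbers $\Ev_U(\phi,1,\chi_i)$ and $1-\zeta$ are algebraic and non-zero. For all but finitely many $p$, the class $\phi$ therefore comes from a class $\Phi\in\hc^q(Y_K,R)$, and the constant \eqref{eq:c} is $c=0$. Now (i$'$) follows from Proposition \ref{prop:key}, with $y=1$ and $\fa$ the maximal ideal of $R$.

\subsection{Independence of the two oldforms}

It remains to prove (ii$'$). Let $h=\#\Cl(U)$. We may assume that $p\nmid h$, and that $K$ and $U$ are unramified at $v$. In particular $v\neq\fw$.

\begin{lemma}\label{lem:ihara-primes}
There are $i\in\{1,2\}$ and a pair $\bl=(\fl_1,\fl_2)$ of primes different from $v$ such that $\Theta_{U,\bl}(\Phi,\chi_i)\in R^\times$, and such that the class of $\varpi_v$ in $\Cl(U_\bl)$ has order divisible by $p$.
\end{lemma}

\begin{proof}
Choose a totally positive $y\in F^\times$ whose finite idele lies in $\varpi_v^hU$. It has valuation $h$ at $v$ and is a unit elsewhere. Since $p\nmid h$, an inertia group at $v$ contains an element $\tau$ that moves $y^{1/p}$. Since $v\nmid p$, the element $\tau$ fixes $\mu_p$ and the $p$-th roots of all units. It is also killed by $\chi_1$, $\chi_2$ and the finite order character $\omega$. The element $\gamma_0$ fixes $y^{1/p}$.

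Take a finite Galois extension of $F$ that contains all these roots and through which the three characters factor. Choose three primes $\fl\nmid pv$, at which $K$ and $U$ are unramified, with Frobenius $\gamma_0\tau$ in this extension. Each satisfies the hypotheses of Lemma \ref{lem:dichotomy}, where now $v_p(1-\zeta)=0$. So two of them, say $\fl_1$ and $\fl_2$, have unit Euler factors for the same $\chi_i$. The first assertion follows from Proposition \ref{prop:euler}.

The kernel of $\Cl(U_\bl)\to\Cl(U)$ is $(\cO/\fl_1\fl_2)^\times/E(U)$, and $\varpi_v^h$ corresponds to the class of $y^{-1}$ in it. We have $\Nm\fl_1\equiv1\pmod p$. By the choice of Frobenius, the $p$-th power residue symbol modulo $\fl_1$ is trivial on $E(U)$ and non-trivial on $y$. So this class has order divisible by $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $i$ and $\bl$ as in Lemma \ref{lem:ihara-primes}, and form the Mazur--Tate style element
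\[
\theta=\sum_{x\in\Cl(U_\bl)}\Theta_{U,\bl}(\bar\Phi,\mathbf{1}_x)\,[x]\in\Fbar[\Cl(U_\bl)].
\]
Since $t_v$ commutes with the $g_J$, the corresponding element for $t_v\bar\Phi$ is $[\varpi_v]^{-1}\theta$.

Suppose that $a\bar\phi+b\,t_v\bar\phi=0$ in $\h^q(Y_{K_0(v)},\Fbar)$. As $t(U)\subset K_0(v)$, we can apply Proposition \ref{prop:boundary} at level $K_0(v)$ to the class $a\bar\Phi+b\,t_v\bar\Phi$. This gives
\[
\big(a+b[\varpi_v]^{-1}\big)\theta=0 .
\]
Let $\Delta$ be the maximal $p$-quotient of $\Cl(U_\bl)$, and apply the ring homomorphism to $\Fbar[\Delta]$ given by $[x]\mapsto\chi_i(x)[x]$. The image of $\theta$ has augmentation $\Theta_{U,\bl}(\bar\Phi,\chi_i)\neq0$, so it is a unit in the local ring $\Fbar[\Delta]$. Hence
\[
a+b\,\chi_i(\varpi_v)^{-1}[\varpi_v]^{-1}=0\quad\text{in }\Fbar[\Delta].
\]
By Lemma \ref{lem:ihara-primes}, the image of $\varpi_v$ in $\Delta$ is non-trivial, so $a=b=0$. This proves (ii$'$), and the theorem follows by \S\ref{sec:reduction}.
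\end{proof}

\end{document}
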